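\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\wh{\widehat}
\def\G{\Gamma}
\def\La{\Lambda}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title[An embedding theorem for profinitely rigid groups]
{Doubles of $\SL(n,\Z)$, limiting trees, and an embedding theorem for profinitely rigid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

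\begin{abstract}
We prove that every group of integer matrices embeds in a finitely presented group that is profinitely rigid in the absolute sense. This applies to arithmetic groups, right-angled Artin groups, cubulated hyperbolic groups, and finite direct products of these. The rigid groups are explicit: for every $n\ge 3$, the double of $\SL(n,\Z)$ along its upper triangular subgroup is determined by its finite quotients among all finitely generated, residually finite groups. The main step is to show that the splitting of the profinite completion of the double is inherited by every finitely generated, residually finite group with that completion.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finitely generated, residually finite group with profinite completion $\wh G$. One calls $G$ {\em profinitely rigid} (in the absolute sense) if, up to isomorphism, it is the only finitely generated, residually finite group with this completion. The first rigid groups containing non-abelian free subgroups were the Kleinian and Fuchsian groups found by Bridson, McReynolds, Reid and Spitler \cite{BMRS1,BMRS2}. Later progress on groups with free subgroups has remained close to low-dimensional topology. For example, Xu \cite{Xu} distinguishes the lattices in ${\rm PSL}(2,\C)$ from one another, and Goel has announced the rigidity of free and surface groups (see \cite{Go} and the account in \cite{KV}).

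Beyond this setting one meets a basic obstruction. A finitely generated proper subgroup $P<G$ may form a {\em Grothendieck pair} with $G$, meaning that $\wh P\to\wh G$ is an isomorphism. Platonov and Tavgen \cite{PT} found such subgroups in a product of two free groups. Bridson, Reid and Spitler \cite{BRS}, and then Bridson and Reid \cite{BR}, found infinitely many in the direct squares of rigid 3-manifold groups. For $\SL(n,\Z)$ and many other lattices of higher rank, representation theory reduces the question of rigidity to the existence of such subgroups \cite{Sp,BK}, and there it stops. The arguments that exclude them in \cite{BMRS1,BMRS2} rely on a description of all finitely generated subgroups, which is not available for a group containing $F_2\times F_2$ or $\SL(3,\Z)$.

One might therefore suspect that rigid groups must have tame subgroups. Our purpose is to show that they need not.

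\begin{letterthm}\label{t:embed}
Every subgroup of $\GL(d,\Z)$ embeds in a finitely presented, residually finite group that is profinitely rigid in the absolute sense.
\end{letterthm}

The groups that are linear over $\Z$ include the arithmetic groups, the polycyclic groups, the right-angled Artin groups, and the cubulated hyperbolic groups \cite{HW,Ag}. The class is closed under finite direct products. Thus the square of the Weeks manifold group, with the uncountable family of fibre products constructed in \cite{BR}, lies in a rigid group. As far as we know, no rigid group in the literature contains $F_2\times F_2$ or an infinite group with property (T).

Since $\GL(d,\Z)<\SL(d+2,\Z)$, Theorem \ref{t:embed} is a consequence of the following result.

\begin{letterthm}\label{t:double}
Let $n\ge 3$ and let $B<\SL(n,\Z)$ be the subgroup of upper triangular matrices. Then the double
$$D=\SL(n,\Z)\ast_B\SL(n,\Z)$$
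is finitely presented, residually finite, and profinitely rigid in the absolute sense.
\end{letterthm}

In particular, $\SL(n,\Z)$ is a retract of a rigid group. Taking $n\geq 4$ and using Mihailova's subgroups of $F_2\times F_2$, we also obtain finitely presented rigid groups with unsolvable membership problem.

Let us explain why the double is more tractable than $\SL(n,\Z)$. Suppose that $\wh\La\cong\wh D$. As in \cite{BMRS1,Sp}, one obtains a homomorphism $\pi:\La\to\SL(n,\Z)$, but its image might have infinite index. If $\La$ splits in the same way as $\wh D$, however, then the edge group supplies a lattice in a maximal unipotent subgroup, and a theorem of Tits forces both vertex groups to be all of $\SL(n,\Z)$. So no description of subgroups is needed. The difficulty is to make $\La$ split, knowing only that it is finitely generated.

We do this in two stages. In Section \ref{s:vfree} we show that the virtually free quotients of $D$ obtained by reducing modulo $m$ have counterparts for $\La$. These are located by counting cocycles. In Section \ref{s:limit} we let $m\to\infty$ in the resulting actions of $\La$ on trees, in the manner of Bestvina \cite{Be} and Paulin \cite{Pa}, and we apply Guirardel's version of the Rips machine \cite{Gu}. The splitting obtained is identified in Section \ref{s:proof}.

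The first stage requires the following statement.

\begin{proposition}\label{p:free}
Let $L$ be a finitely generated group that is residually a finite $2$-group. If $\wh L$ is a free profinite group, then $L$ is free.
\end{proposition}

By work of Jaikin-Zapirain \cite{JZ}, this is equivalent to the rigidity of free groups, announced in \cite{Go}, and we claim no priority for it. We have not seen the argument of \cite{Go}. So that Theorems \ref{t:embed} and \ref{t:double} do not depend on an announcement, we prove the proposition in Section \ref{s:free}.

\section{Preliminaries}

\subsection{Profinite completions}
We write $Z^1(G,M)$ for the space of $1$-cocycles, so that
$$\dim Z^1(G,M)=\dim M+\dim H^1(G,M)-\dim H^0(G,M).$$
Representations of a finitely generated group $G$ over a finite field or over $\Z_p$ extend uniquely to continuous representations of $\wh G$, and so do cocycles with values in them. These objects therefore depend only on $\wh G$.

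Finitely generated subgroups of a finitely generated virtually free group are closed in the profinite topology, by M.~Hall's theorem. For standard facts about free profinite and free pro-$p$ groups we refer to \cite{RZ}.

\subsection{The group $\SL(n,\Z)$}\label{s:sl}
Fix $n\ge3$ and put $\G=\SL(n,\Z)$. This is a perfect group. Let $e_{ij}$ be the elementary matrices and let $\G(m)$ be the kernel of $\G\to Q_m:=\SL(n,\Z/m)$. We need four classical facts.
\begin{enumerate}
\item Every subgroup of finite index contains some $\G(m)$, and $\G(m)$ is the normal closure of $e_{1n}^m$ \cite{BMS}.
\item Every finite-dimensional complex representation of $\G$ is the product of an algebraic representation and a commuting one with finite image. Also, $H^1(\G(m),M)=0$ for every finite-dimensional representation $M$ of $\G(m)$ in characteristic $0$ \cite[\S16]{BMS}.
\item The subgroup generated by the $e_{ij}^m$ contains $\G(m^2)$ \cite{Ti}.
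\item Solvable subgroups of $\G$ are polycyclic and are closed in the congruence topology \cite[Chapters 2 and 4]{Se}.
\end{enumerate}

The quotient $\G(m)/\G(m^2)\cong\mathfrak{sl}_n(\Z/m)$ is generated by the $e_{ij}^m$ and the elements $e_{i+1,i}e_{i,i+1}^me_{i+1,i}^{-1}$. So (3) implies that $\G(m)$ is generated by $n^2-1$ conjugates of $e_{1n}^m$ in $\G$.

Note too that every homomorphism from $\G(m)$ to a free profinite group is trivial. Indeed, a non-trivial element of a free profinite group survives in the torsion-free abelianisation of some open subgroup, whereas the finite-index subgroups of $\G$ have finite abelianisation.

\subsection{The double and its virtually free quotients}
Write $D=\G_1\ast_B\G_2$. This group is finitely presented because $B$ is finitely generated. Let $C_m$ be the image of $B$ in $Q_m$ and put
$$V_m=Q_m\ast_{C_m}Q_m=D/\<\!\<\G_1(m),\G_2(m)\>\!\>.$$
As $B$ is closed in the congruence topology, each reduced word of $D$ remains reduced in some $V_m$. Hence $D$ is residually finite. By (1), every finite quotient of $D$ factors through some $V_m$, so $\wh D=\varprojlim\wh V_m$.

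The folding map $D\to\G$ induces $\rho:\wh D\to\SL(n,\wh\Z)$. Let $D(m)$ and $F_m$ be the kernels of $D\to Q_m$ and $V_m\to Q_m$. Then $D(m)$ is the fundamental group of a graph of groups with two vertex groups $\G_i(m)$ and with edges indexed by $Q_m/C_m$. The edge groups are the corresponding conjugates of $B\cap\G(m)$. The group $F_m$ is the fundamental group of the underlying graph, so it is free of rank $[Q_m:C_m]-1$.

From now on, $m$ ranges over those factorials for which $[Q_m:C_m]>2n^2$. In Sections \ref{s:rep} to \ref{s:proof}, $\La$ is a finitely generated, residually finite group with $\wh\La=\wh D$. It is perfect, because $D$ is.

\subsection{L\"uck approximation}\label{s:luck}
Let $J$ be a finite matrix over $\Z G$. For a normal subgroup $K<G$ of finite index and a field $k$, let $\rk_K^k(J)$ be the rank of the induced map of free $k[G/K]$-modules, as a $k$-linear map, divided by $[G:K]$. L\"uck's theorem \cite{Lu} states that along any descending chain of such subgroups with trivial intersection, $\rk^\Q_{K}(J)$ converges to the von Neumann rank of $J$. In particular, the limit is independent of the chain.

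\section{A representation into $\SL(n,\Z)$}\label{s:rep}

The argument in this section is an instance of the Galois rigidity method of \cite{BMRS1,Sp}. Call an $n$-dimensional complex representation {\em rigid} if it is irreducible and has $H^1(-,\ad)=0$, where $\ad$ is the conjugation action on $n\times n$ matrices.

\begin{lemma}\label{l:two}
$D$ has exactly two rigid representations up to conjugacy: the folding map and its dual.
\end{lemma}

\begin{proof}
By \S\ref{s:sl}(2), each restriction to $\G_i$ is standard, is dual to the standard representation, or has finite image. The Mayer--Vietoris sequence gives
$$H^1(D,\ad)=\ad^B/(\ad^{\G_1}+\ad^{\G_2}).$$
The standard representation and its dual differ on $B$, since only in the former is the image of $e_{12}-1$ fixed by all unipotent elements of $B$. In both, the centraliser of $B$ consists of scalars. So if $B$ has infinite image we get the two representations listed, and these are rigid.

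It remains to exclude a non-trivial representation in which both $\G_i$ have finite image. The characters of $\<e_{12},\dots,e_{1n}\>$ that occur in it are permuted by $\SL(n-1,\Z)$. The orbit of a character of order $k>1$ has more than $n$ elements unless $(n,k)=(3,2)$. Hence $n=3$ and both $\G_i$ act through $\SL(3,\F_2)$, necessarily irreducibly. The image of $B$ has order $8$, so it acts reducibly. Thus $H^1(D,\ad)\ne0$.
\end{proof}

\begin{proposition}\label{p:pi}
There is a homomorphism $\pi:\La\to\G$ such that, for every prime $p$, the representation $\pi$ is conjugate in $\GL(n,\Z_p)$ to the $p$-component $\rho_p$ of $\rho|_\La$ or to its dual.
\end{proposition}

\begin{proof}
The matrix entries of finitely many representations of $\La$ generate a ring that embeds in some $\Z_p$ \cite{Ca}. Extending to $\wh\La$ and restricting to $D$ preserves absolute irreducibility, non-conjugacy and the vanishing of $H^1(-,\ad)$. So $\La$ has at most two rigid representations. For any $p$ and any embedding $\Q_p\to\C$, two are provided by $\rho_p$ and its dual. Let $\sigma$ be one of them.

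The group ${\rm Aut}(\C)$ permutes the two characters, so the trace field of $\sigma$ has degree at most $2$. It embeds in every $\Q_p$, with the traces landing in $\Z_p$. Hence the traces lie in $\Z$. The $\Q$-span of $\sigma(\La)$ is a central simple algebra that splits at every finite prime, so it is ${\rm Mat}(n,\Q)$. The $\Z$-span is an order, so it preserves a lattice. As $\La$ is perfect, $\sigma$ is therefore conjugate to a map $\pi:\La\to\G$.

Finally, $\rho_p(\La)$ is dense in $\SL(n,\Z_p)$. So an element of $\GL(n,\Q_p)$ that conjugates $\rho_p$ or its dual to $\pi$ conjugates $\SL(n,\Z_p)$ into itself. It must be a scalar multiple of an element of $\GL(n,\Z_p)$.
\end{proof}

Thus the reductions of $\pi$ and $\rho|_\La$ modulo $m$ differ by an automorphism of $Q_m$. We write $\La(m)$ for their common kernel. It has the same profinite completion as $D(m)$.

\section{Virtually free quotients}\label{s:vfree}

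Let $f_m:\La\to L_m$ be the map onto the image of $\La$ in $\wh V_m$. A finitely generated dense subgroup of $\wh V_m$ need not be virtually free, and at this stage it is not even clear that $f_m$ has a kernel. We shall prove that $L_m$ has the same shape as $V_m$.

Fix $m$, let $r$ be the rank of $F_m$, and let $L=f_m(\La(m))<\wh F_m$. The starting point is that the quotient $F_m$ of $D(m)$ can be recognised by counting cocycles.

\begin{lemma}\label{l:count}
If $M$ is a finite-dimensional representation of $D(m)$ in characteristic $0$, then $\dim Z^1(D(m),M)\le r\dim M$. Equality holds if and only if the action factors through $F_m$.
\end{lemma}

\begin{proof}
Let $c_1,c_2$ and $c_e$ be the codimensions of the subspaces fixed by the vertex groups and the edge groups. The vertex groups have vanishing $H^1$, so the Mayer--Vietoris sequence gives
$$\dim Z^1(D(m),M)=r\dim M+c_1+c_2-\sum_ec_e.$$
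Fix $i$. For $x\in\G_i$ let $c(x)$ be the codimension of the subspace fixed by $xe_{1n}^mx^{-1}$. This depends only on the image of $x$ in $Q_m$, and $c(x)\le c_e$ for $e=xC_m$. Choose $x_1,\dots,x_{n^2-1}$ so that the corresponding conjugates of $e_{1n}^m$ generate $\G_i(m)$. Then $c_i\le\sum_jc(gx_j)$ for all $g\in\G_i$. Averaging over $Q_m$, we get
$$c_i\le\frac{n^2-1}{[Q_m:C_m]}\sum_ec_e.$$
The fraction is less than $1/2$. So $c_1+c_2\le\sum_e c_e$, with equality only if all of these codimensions vanish.
\end{proof}

The use of representation varieties in the next proof is modelled on \cite{JZ}.

\begin{lemma}\label{l:resp}
For every prime $p$, the group $L$ embeds in the maximal pro-$p$ quotient of $\wh F_m$.
\end{lemma}

\begin{proof}
Fix $N$. For a finitely generated group $H$, let $X(H)$ be the closed subset of the $\Z$-scheme ${\rm Hom}(H,\GL_N)$ on which $\dim Z^1\ge rN$, with coefficients in the natural $N$-dimensional module. By Lemma \ref{l:count}, $X(D(m))$ agrees with ${\rm Hom}(F_m,\GL_N)$ in characteristic $0$. By constructibility it does so in all large characteristics. Hence $X=X(\La(m))$ has $|\GL(N,\F_q)|^r$ points over each finite field $\F_q$ of large characteristic. By the Lang--Weil estimates, the geometric fibres of $X$ at large primes have dimension $rN^2$, with exactly one irreducible component of that dimension. The same therefore holds in characteristic $0$. Let $X_0$ be this component over $\Q_p$.

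Let $\phi:\wh F_m\to\GL(N,\Z)$ be continuous with finite image. Let $a_1,\dots,a_r$ be a basis of $F_m$, and let $\xi_1,\dots,\xi_r$ be $N\times N$ matrices of indeterminates. Define
$$\tilde\phi:\wh F_m\to\GL(N,\Z_p[[\xi]]),\qquad a_i\mapsto\phi(a_i)(1+\xi_i).$$
The entries of $\tilde\phi(L)$ generate a $\Q_p$-algebra. It is the coordinate ring of an irreducible variety $Z_\phi$ of representations of $\La(m)$, and $Z_\phi$ contains $\phi$. The continuous cocycles of $\wh F_m$ in $\Z_p[[\xi]]^N$ form a free module of rank $rN$, and they restrict injectively to $L$. So $Z_\phi\subset X$.

Differentiating $\tilde\phi$ at $\xi=0$ in any non-zero direction gives a non-zero continuous cocycle, which cannot vanish on the dense subgroup $L$. Thus $rN^2$ of the entries have independent linear terms, and they are algebraically independent. It follows that $Z_\phi=X_0$ for every $\phi$.

Suppose that $\lambda\in\La(m)$ dies in the maximal pro-$p$ quotient of $\wh F_m$. When $\phi$ is trivial, $\tilde\phi$ has pro-$p$ image, so it kills $\lambda$. Hence every point of $X_0$ kills $\lambda$, and so does every $\phi$. As $N$ was arbitrary, $f_m(\lambda)=1$.
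\end{proof}

\begin{lemma}\label{l:compl}
The map $\wh L\to\wh F_m$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $K<L$ be a normal subgroup of finite index and put $M=\Q[L/K]$. We must show that the map $\wh{D(m)}=\wh{\La(m)}\to L/K$ factors through $\wh F_m$. Since
$$\dim Z^1(D(m),M)=\dim Z^1(\La(m),M)\ge\dim Z^1(L,M),$$
Lemma \ref{l:count} reduces this to the inequality $\dim Z^1(L,M)\ge r\dim M$.

Choose $d$ generators for $L$. Finitely many relators suffice to cut out $Z^1(L,M)$ in $M^d$. Let $J$ be their Fox Jacobian, a matrix over $\Z L$. We want $\rk^\Q_K(J)\le d-r$. Choose $p$ with $\rk_K^{\F_p}(J)=\rk_K^\Q(J)$. By Lemma \ref{l:resp}, there is a descending chain of kernels $K_i<L$ of maps to finite $p$-quotients of $\wh F_m$, with $\bigcap K_i=1$.

As $K/(K\cap K_i)$ is a $p$-group, the $L$-module $\F_p[L/(K\cap K_i)]$ has a filtration whose quotients are copies of $\F_p[L/K]$. The rank of a block triangular matrix is at least the sum of the ranks of its diagonal blocks, so
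$$\rk^\Q_K(J)=\rk^{\F_p}_K(J)\le\rk^{\F_p}_{K\cap K_i}(J)\le\rk^\Q_{K\cap K_i}(J).$$
By \S\ref{s:luck}, the last term has the same limit as $\rk^\Q_{K_i}(J)$. And $\rk^\Q_{K_i}(J)\le d-r$, because the continuous cocycles of $\wh F_m$ in $\Z_p[L/K_i]$ have rank $r[L:K_i]$ and restrict injectively to $L$.
\end{proof}

By Proposition \ref{p:free}, $L$ is free. So $L_m$ is virtually free, with $\wh L_m=\wh V_m$. Its structure can now be read off in the usual way (cf.~\cite{GZ}).

\begin{proposition}\label{p:vfree}
$L_m=Q\ast_CQ'$, where $Q$ and $Q'$ are conjugate in $\wh V_m$ to the two vertex groups of $V_m$, and $C$ is conjugate to $C_m$.
\end{proposition}

\begin{proof}
Being perfect and virtually free, $L_m$ is the fundamental group of a finite tree of finite groups. We may assume that each edge group is proper in the adjacent vertex groups. In the profinite completion of any such group, the vertex groups represent the distinct conjugacy classes of maximal finite subgroups, and the intersection of two distinct maximal finite subgroups is conjugate into an edge group \cite{ZM}. Apply this to both $L_m$ and $V_m$. We see that there are two vertex groups, as described, and that $C$ is conjugate into $C_m$. Finally, $L_m$ and $V_m$ have the same Euler characteristic, so $|C|=|C_m|$.
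\end{proof}

Let $T_m$ be the Bass--Serre tree of this splitting of $L_m$.

\begin{lemma}\label{l:unique}
If $L_m=A_1\ast_EA_2$ is a non-trivial splitting, then $E$ contains a conjugate of $C$. If $|E|\le|C|$, then $A_1$ and $A_2$ are the stabilisers of adjacent vertices of $T_m$. Moreover, ${\rm Out}(L_m)$ is finite.
\end{lemma}

\begin{proof}
In the tree $S$ of the splitting, $Q$ and $Q'$ fix vertices $x$ and $x'$. These are distinct, since $Q$ and $Q'$ generate $L_m$. The first assertion holds because $C$ fixes $[x,x']$.

If $|E|\le|C|$, then each edge of $[x,x']$ has stabiliser exactly $C$. The equivariant map $T_m\to S$ sending the base edge to $[x,x']$ is then locally injective, hence injective. As $S$ has a single orbit of edges, this map is an isomorphism.

It follows that every automorphism of $L_m$ can be composed with an inner one so as to preserve the finite generating set $Q\cup Q'$.
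\end{proof}

\section{The limiting tree}\label{s:limit}

The maps $f_m$ form an inverse system, and their kernels have trivial intersection.

\begin{definition}
An element $\lambda\in\La$ is {\em bounded} if $f_m(\lambda)$ has finite order for all $m$. A subgroup $E<\La$ is {\em slim} if $f_m(E)$ is conjugate in $\wh V_m$ into $C_m$ for all $m$. A subgroup is {\em admissible} if it is slim, or has the form $E_0\rtimes\<\gamma\>$ with $E_0$ slim and $\gamma$ unbounded.
\end{definition}

To verify either of the first two conditions, it is enough to do so for infinitely many $m$. An unbounded element is hyperbolic in $T_m$ for all large $m$. Since $C_m$ is finite, a subgroup is slim if all of its finitely generated subgroups are.

\begin{lemma}\label{l:slim}
\begin{enumerate}
\item If $E$ is slim, then $\pi|_E$ is injective and $E$ is polycyclic.
\item If $H<\La$ is solvable and $f_m(H)$ is infinite, then every $\delta\in H$ for which $f_m(\delta)$ has finite order is bounded.
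\item Admissible subgroups are closed in the profinite topology of $\La$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\lambda\in E\cap\ker\pi$, then $f_m(\lambda)$ is a torsion element of $\wh F_m$ for all $m$, so $\lambda=1$. The congruence images of $\pi(E)$ are solvable of bounded derived length, so \S\ref{s:sl}(4) applies.

(2) Solvable subgroups of virtually free groups are virtually cyclic. Choose $\gamma\in H$ with $f_m(\gamma)$ of infinite order. If $f_{m'}(\delta)$ had infinite order for some $m'>m$, it would share a non-zero power with $f_{m'}(\gamma)$. Projecting to $L_m$ gives a contradiction.

(3) If $E$ is slim, its closure $E'$ in $\La$ has the same images in the $L_m$, so $E'$ is slim. Then $\pi(E')=\pi(E)$ by \S\ref{s:sl}(4), and $E'=E$ by (1).

Now let $\delta$ lie in the closure of $E=E_0\rtimes\<\gamma\>$. By Hall's theorem, $f_m(\delta)\in f_m(E)$ for all $m$. Fix $m$ with $f_m(\gamma)$ of infinite order. After multiplying by an element of $E$, we may assume that $f_m(\delta)=1$. Then $f_{m'}(\delta)\in f_{m'}(E_0)$ for all $m'>m$, so $\delta\in E_0$.
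\end{proof}

In the following statement, stabilisers are pointwise. An arc is {\em unstable} if some subarc has a strictly larger stabiliser.

\begin{theorem}[{\cite[Main Theorem]{Gu}}]\label{t:gui}
Let a finitely generated group $G$ act minimally and non-trivially on an $\R$-tree $Y$. Suppose that the stabilisers of any nested decreasing sequence of arcs are eventually constant. Suppose also that the stabiliser of each unstable arc is finitely generated and is not conjugate to a proper subgroup of itself. Then either $G$ splits over the stabiliser of an unstable arc or of an infinite tripod, or else $Y$ is a graph of actions in which each vertex action $G_v\curvearrowright Y_v$ is of one of the following types:
\begin{enumerate}
\item simplicial;
\item Seifert: modulo its kernel, the action is dual to an arational measured foliation on a compact $2$-orbifold;
\item axial: $Y_v$ is a line, and the image of $G_v$ in ${\rm Isom}(Y_v)$ is finitely generated with dense orbits.
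\end{enumerate}
\end{theorem}

\begin{proposition}\label{p:split}
$\La$ splits non-trivially over an admissible subgroup.
\end{proposition}

\begin{proof}
Fix a finite generating set of $\La$. Let $x_m\in T_m$ minimise the largest displacement by a generator, and let $\ell_m\ge1$ be this minimum. Rescale $T_m$ by $1/\ell_m$ and take the limit of $(T_m,x_m)$ along a non-principal ultrafilter. We get an action of $\La$ on an $\R$-tree with no global fixed point. Let $Y$ be the minimal subtree. We do not need to know whether $\ell_m$ is bounded. Below, ``almost all $m$'' and $o(\ell_m)$ refer to the ultrafilter.

A bounded element fixes a point of $Y$. The fixed set of an unbounded element lies in the limit of its axes, so it contains no tripod.

\smallskip
{\em Arc stabilisers are admissible.} Let $I\subset Y$ be an arc with stabiliser $H(I)$, approximated by segments $I_m\subset T_m$. Each element of $H(I)$ acts on $I_m$, away from end segments of length $o(\ell_m)$, as a translation through a distance $o(\ell_m)$. This distance vanishes for almost all $m$ exactly when the element is bounded. So the bounded elements form a subgroup $E(I)$ that contains all commutators. Any finite subset of $E(I)$ fixes an edge of $T_m$ for almost all $m$, so $E(I)$ is slim.

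Suppose that $H(I)\ne E(I)$. For large $m$, the group $f_m(H(I))$ is infinite, virtually cyclic and finite-by-abelian, so it maps onto $\Z$ with finite kernel. By Lemma \ref{l:slim}(2), the kernel of $H(I)\to\Z$ is $E(I)$. Thus $H(I)=E(I)\rtimes\<\gamma\>$ is admissible. We also see that every subgroup fixing a tripod is slim.

\smallskip
{\em Unstable arcs have slim stabilisers.} Suppose that $H(I)$ contains an unbounded element $\gamma$, and let $J\subset I$ be a subarc. By the previous step, for large $m$ the group $H(J)$ acts by translations on the axis of $\gamma$ in $T_m$. The translation length of any given element is a fixed multiple of that of $\gamma$, hence is $o(\ell_m)$. The axis contains all but $o(\ell_m)$ of $I_m$. So $H(J)$ fixes $I$.

\smallskip
{\em Theorem \ref{t:gui} applies.} An ascending union of slim subgroups is slim, hence finitely generated. With the previous step, this gives the chain condition. If $E$ is slim and $gEg^{-1}\le E$, then these two groups have the same finite image in each $L_m$. They are equal by Lemma \ref{l:slim}(3).

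If $\La$ splits over an arc or tripod stabiliser, we are done. Otherwise $Y$ is a graph of actions. There is no axial vertex. Indeed, its group $G_v$ would be solvable. Given $\gamma,\delta\in G_v$ acting as non-trivial translations, Lemma \ref{l:slim}(2) shows that $\gamma^a\delta^b$ is bounded for some $a,b\ne0$. So all translation lengths are commensurable, and the finitely generated image of $G_v$ is discrete.

If there is a Seifert vertex, its kernel fixes a tripod and so is slim. Its orbifold contains an essential two-sided simple closed curve, which is hyperbolic in $Y$ because the foliation is arational. Cutting along this curve splits $\La$ over an extension of the kernel by an unbounded element, as required. If all vertex actions are simplicial, then so is $Y$, and $\La$ splits over an arc stabiliser.
\end{proof}

\section{Identifying the splitting: proof of Theorem \ref{t:double}}\label{s:proof}

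As $\La$ is perfect, it is not an HNN extension. So Proposition \ref{p:split} gives a non-trivial splitting $\La=\La_1\ast_E\La_2$ with $E$ admissible. Put $A_i=f_m(\La_i)$ and $E_m=f_m(E)$.

\begin{lemma}\label{l:push}
$L_m=A_1\ast_{E_m}A_2$, and this splitting is non-trivial for large $m$.
\end{lemma}

\begin{proof}
Let $\phi$ be a map from $L_m$ onto a finite group. Then $\La$ maps onto the virtually free group $W=\phi(A_1)\ast_{\phi(E_m)}\phi(A_2)$. The induced map $\wh D\to\wh W$ sends each $\G_i(m)$ into the kernel of $\wh W\to\phi(L_m)$, which is a free profinite group. So it kills both $\G_i(m)$, by \S\ref{s:sl}. Hence $\La\to W$ factors through $L_m$.

Since $E_m$ is closed in $L_m$, each non-trivial element of the abstract amalgam $A_1\ast_{E_m}A_2$ survives in some such $W$. Therefore this amalgam injects into $L_m$. The last assertion follows from Lemma \ref{l:slim}(3).
\end{proof}

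\begin{lemma}\label{l:isslim}
$E$ is slim.
\end{lemma}

\begin{proof}
If not, then for large $m$ the group $E_m$ has a central element $c$ of infinite order. Let $\tau$ be the automorphism of $L_m$ that fixes $A_1$ and conjugates $A_2$ by $c$. By Lemma \ref{l:unique}, some $\tau^k$ with $k>0$ is conjugation by an element $g$, which centralises $A_1$. If $g$ has finite order, then a power of $\tau$ is trivial, so a non-zero power of $c$ centralises $A_2$.

In either case one of the vertex groups, say $A_2$, centralises an element of infinite order. It therefore acts by translations on a line in $T_m$, with a kernel of order at most $|C|$. By Lemma \ref{l:unique}, $E_m$ contains a finite subgroup of order $|C|$, which must be this kernel. So $E_m$ is normal in $A_2$, with non-trivial cyclic quotient. Killing $A_1$ gives a map from $L_m$ onto this quotient. But $L_m$ is perfect.
\end{proof}

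\begin{proof}[Proof of Theorem \ref{t:double}]
By Lemmas \ref{l:unique}, \ref{l:push} and \ref{l:isslim}, for all large $m$ the groups $f_m(\La_1)$ and $f_m(\La_2)$ are the stabilisers of adjacent vertices of $T_m$, and $f_m(E)$ is the stabiliser of the edge between them. In particular, every element of $\La_i$ is bounded. So $\pi$ is injective on $\La_i$, as in Lemma \ref{l:slim}(1). By Propositions \ref{p:pi} and \ref{p:vfree}, $\pi(\La_i)$ maps onto every $Q_m$, and $\pi(E)$ maps onto a subgroup of order $|C_m|$.

By the same propositions and compactness, the closure of $\pi(E)$ in $\SL(n,\Z_p)$ is conjugate in $\GL(n,\Z_p)$ to the closure of $B$. So the identity component of the Zariski closure of $\pi(E)$ is a maximal unipotent subgroup defined over $\Q$. It preserves a unique complete flag, which is rational and is preserved by $\pi(E)$. As $\G$ acts transitively on such flags, we may conjugate $\pi$ so that $\pi(E)\le B$. These two groups then have the same image in every $Q_m$. So $\pi(E)=B$, by \S\ref{s:sl}(4).

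Choose $g\in\pi(\La_i)$ congruent modulo $m$ to an antidiagonal matrix $w\in\G$. Then $g$ lies in the big Bruhat cell, so $g=bwb'$ with $b,b'$ rational and upper triangular. Since $\pi(\La_i)$ contains $B$ and $gBg^{-1}$, the group $b^{-1}\pi(\La_i)b$ contains lattices in both the upper and the lower rational unitriangular groups. By \S\ref{s:sl}(3), it contains a congruence subgroup, and hence so does $\pi(\La_i)$. As $\pi(\La_i)$ maps onto every $Q_m$, it is all of $\G$.

Thus $\pi$ identifies both pairs $(\La_i,E)$ with $(\G,B)$, and the two identifications agree on $E$. So $\La\cong D$.
\end{proof}

\section{Groups with free profinite completion}\label{s:free}

In this section we prove Proposition \ref{p:free}. The notation is independent of Sections \ref{s:rep} to \ref{s:proof}.

The group $L$ embeds in its pro-$2$ completion, which is free pro-$2$, so $L$ is torsion-free. By the theorems of Grushko and Stallings, it suffices to derive a contradiction from a decomposition $L=G\ast G'$ with $G$ one-ended. Being a retract of $L$, the group $G$ also embeds in its pro-$2$ completion, which is free pro-$2$ of some rank $s$. We have $G^{\rm ab}\cong\Z^s$, and $s\ge2$ since $G$ is not cyclic.

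Let $H<G$ have finite index and put $s_H=(s-1)[G:H]+1$. Then
\begin{equation}\label{e:Z1}
\dim Z^1(H,M)=s_H\dim M
\end{equation}
for every prime $q$ and every finite $\F_qH$-module $M$. For $H=G$, this follows from the freeness of $\wh L$ on letting $G'$ act trivially. The general case follows from Shapiro's lemma. In particular, $H^{\rm ab}\cong\Z^{s_H}$. We shall find a module that violates (\ref{e:Z1}).

\subsection{An HNN decomposition}
The first step is close in spirit to work of Fisher \cite{Fi} and of Feighn and Handel \cite{FH}. Put $G_0=G$ and $G_{i+1}=G_i^2[G_i,G_i]$. This chain has trivial intersection, and its terms have torsion-free abelianisation. So it witnesses that $G$ is RFRS, and we can apply the following theorem of Kielak \cite[Theorem 5.2]{Ki}, whose proof selects $H$ from the given chain.

\begin{theorem}\label{t:kielak}
Let $N$ be the cokernel of a square matrix over $\Q G$ of full von Neumann rank. There are a subgroup $H=G_i$ and a non-empty open cone $\mathcal U=-\mathcal U$ in $H^1(H,\R)$ such that $\wh{\Q H}{}^\psi\otimes_{\Q H}N=0$ for all $\psi\in\mathcal U$. Here $\wh{\Q H}{}^\psi$ is the Novikov ring.
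\end{theorem}

\begin{lemma}\label{l:hnn}
Some subgroup $H<G$ of finite index is an HNN extension $\<F,t\mid tAt^{-1}=A'\>$, where $F$ is a finitely generated free group and $A,A'$ are free factors of corank $s_H-1$. The action on the Bass--Serre tree is acylindrical.
\end{lemma}

\begin{proof}
{\em Choice of $H$ and $t$.} Let $\Phi<G$ be generated by $s$ elements that map to a basis of $G^{\rm ab}$. Write $I$ for augmentation ideals, and put
$$N=I_G/\Z G\, I_\Phi=\ker(\Z[G/\Phi]\to\Z).$$
This module is finitely generated and $N=I_GN$. So it is a quotient of the cokernel of a square matrix congruent to the identity modulo $I_G$. That matrix is invertible over each local ring $\F_2[G/G_i]$, so it has full von Neumann rank by \S\ref{s:luck}. Let $H$ and $\mathcal U$ be given by Theorem \ref{t:kielak}, and put $\Phi_1=\Phi\cap H$. Since $\Phi$ is pro-$2$ dense, $G=H\Phi$. So $N=I_H/\Z H\,I_{\Phi_1}$, and $\Phi_1$ is generated by a basis of the free pro-$2$ completion $\overline H$ of $H$.

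There is a map $\psi:H\to\Z$ in $\mathcal U$ with $\psi(\Phi_1)=\Z$. To see this, note that the image $\Omega$ of $\Phi_1$ in $H^{\rm ab}$ has odd index $q$. Restrict an epimorphism $G\to\Z$ to $H$ and rescale it to an epimorphism $\psi_0$. The index of $\psi_0(\Phi_1)$ is both odd and a power of $2$, so $\psi_0$ is primitive in ${\rm Hom}(\Omega,\Z)$. The primitive vectors congruent to $\psi_0$ modulo $q$ extend to $H$, and they meet every open cone because $s_H\geq 2$.

Put $K=\ker\psi$ and $e=s_H-1$. After Nielsen moves, $\Phi_1$ is generated by an element $t$ with $\psi(t)=1$ and a set $\mathcal Y\subset K$ of size $e$. Choose a finite set $\mathcal X\subset K$ with $H=\<t,\mathcal Y,\mathcal X\>$. Write $\mathcal X_j$ and $\mathcal Y_j$ for the conjugates of $\mathcal X$ and $\mathcal Y$ by $t^j$.

\smallskip
{\em The splitting.} The classes of the $x-1$, for $x\in\mathcal X$, generate $N$, and they vanish over the Novikov rings of $\pm\psi$. By truncating the Novikov coefficients, we see that each $x-1$ lies in
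$$\sum_{0<j\le c}\Q K\,t^j(\mathcal X-1)+\sum_{|j|\le c}\Q K\,t^j(\mathcal Y-1)+\Q H(t-1)$$
for some $c$. Apply the left $\Q K$-linear map $\Q H\to\Q K$ that sends every $t^j$ to $1$. An element $x$ belongs to a subgroup $P<K$ as soon as $x-1\in\Q K\,I_P$. So $\mathcal X_0$ lies in the subgroup generated by $\mathcal X_1,\dots,\mathcal X_c$ and the $\mathcal Y_j$ with $|j|\le c$. For large $c$, the same holds with $\mathcal X_{-1},\dots,\mathcal X_{-c}$.

For $b-a\ge c$, let $K[a,b]$ be generated by the $\mathcal X_j$ with $a\le j\le b$ and the $\mathcal Y_j$ with $a-c\le j\le b+c$. We have shown that
$$K[a,b+1]=\<K[a,b],\mathcal Y_{b+c+1}\>,\qquad K[a-1,b]=\<K[a,b],\mathcal Y_{a-c-1}\>.$$
The closure of $K[a,a+w]$ in $\overline H$ is free pro-$2$, of rank $\nu(w)$ say, and $\nu(w+1)\le\nu(w)+e$. On the other hand $\nu(w)\ge ew$, as one sees by mapping $\overline H$ onto $\F_2^e\wr\Z/2^i$ with $i$ large. Hence $\nu(w+1)=\nu(w)+e$ for large $w$. For such $w$, the closures of the two displayed groups are free pro-$2$ products. An abstract free product embeds in the corresponding free pro-$2$ product, so each displayed group is the free product of $K[a,b]$ and a free group of rank $e$.

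Fix a large $w$, and put $A=K[0,w]$, $A'=K[1,w+1]$ and $F=K[0,w+1]$. By induction on $j$, the amalgam of $F,tFt^{-1},\dots,t^jFt^{-j}$ along the intervening conjugates of $A$ maps isomorphically to $K[0,w+1+j]$. Thus $H$ is the stated HNN extension.

\smallskip
{\em Freeness and acylindricity.} In a free pro-$2$ group, a non-trivial finitely generated closed normal subgroup has finite index. Also, a closed subgroup of a profinite group is not conjugate to a proper subgroup of itself. Taking closures in $\overline H$, we deduce:
\begin{itemize}
\item[$(\dagger)$] if $1\ne P<K$ is finitely generated and $P\le hPh^{-1}$, then $\psi(h)=0$.
\end{itemize}
The one-ended Grushko factors of $A$, of $F$ and of $A'$ determine the same finite set of $K$-conjugacy classes. This set is permuted by $t$, so it is empty by $(\dagger)$. Hence $F$ is free.

Free factors are malnormal, so a segment of the Bass--Serre tree with non-trivial stabiliser is monotone for the height function given by $\psi$. Let $\mathcal A_j$ be the family of non-trivial stabilisers of ascending segments of length $j$ that begin with the edge $A$. Then $\mathcal A_{j+1}$ consists of the non-trivial intersections of $A$ with $F$-conjugates of members of $t\mathcal A_jt^{-1}$. By Kurosh's theorem, the $\mathcal A_j$ form a descending sequence of free factor systems of $A$, so they stabilise at some $\mathcal A$. Each member of $\mathcal A$ lies in an $F$-conjugate of a member of $t\mathcal At^{-1}$, and $\mathcal A$ has finitely many conjugacy classes. So $\mathcal A$ is empty by $(\dagger)$.
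\end{proof}

By the combination theorem \cite{BF,Ka}, $H$ is hyperbolic and $A$ and $F$ are quasiconvex. Let $k=\F_2$. The HNN presentation is aspherical and has deficiency $s_H$. So (\ref{e:Z1}) says that $H^2(H,M)=0$ for every finite $kH$-module $M$.

Put $S=H^2(H,kH)$, regarded as a left module. It is non-zero because $H$ is torsion-free and not free. Since $H^2(H,M^*)$ is dual to ${\rm Hom}_H(S,M)$, we will have our contradiction if $S$ has a non-zero finite quotient.

\subsection{The module $S$}

\begin{lemma}\label{l:module}
Let $P$ be $A$ or $F$. Every finite subset of $S$ lies in a finitely presented $kP$-submodule that has a free complement.
\end{lemma}

\begin{proof}
As $H$ is one-ended, $\partial H$ is a locally connected continuum of dimension $1$, and $S\cong\check H^1(\partial H,k)$ \cite{BM,Sw}. The limit set $\partial P$ is totally disconnected. The group $P$ acts freely, properly and cocompactly on $\partial H\smallsetminus\partial P$ \cite{Swe}. Let $Z$ be the quotient. The exact sequence of the pair $(\partial H,\partial P)$ exhibits $S$ as the quotient of
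$$H^1_c(\partial H\smallsetminus\partial P,k)=\check H^1(Z,kP)$$
by the image of the finitely generated module $\check H^0(\partial P,k)$. So it suffices to show that $\check H^1(Z,kP)$ is the direct sum of a finitely presented module and a free one.

The space $Z$ is compact, locally connected and at most $1$-dimensional. It therefore has a cofinal sequence of finite covers by connected open sets whose nerves $Z_j$ are graphs, and $\check H^1(Z,kP)=\varinjlim H^1(Z_j,kP)$. Since the sets are path-connected, $Z\to Z_j$ is bijective on components and surjective on fundamental groups. Hence so is $Z_{j+1}\to Z_j$. In suitable bases, an epimorphism of finitely generated free groups simply kills some basis elements. So $H^1(Z_{j+1},kP)$ is the direct sum of $H^1(Z_j,kP)$ and a free module. Each of these modules is finitely presented, and the claim follows.
\end{proof}

\subsection{Closing up with Frobenius}
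We shall build a finite quotient of $S$ on which $t$ acts as a Frobenius map. This device comes from Borisov and Sapir \cite{BS}. We need the following theorem of Hrushovski, in the form proved by Varshavsky \cite{Va}.

\begin{theorem}\label{t:frob}
Let $\alpha,\beta:\Sigma'\to\Sigma$ be dominant morphisms of irreducible varieties over $\bar k$, with $\Sigma$ defined over $k$. Then $\beta(z)={\rm Fr}(\alpha(z))$ for some $z\in\Sigma'(\bar k)$ and some power ${\rm Fr}$ of the Frobenius map.
\end{theorem}

Let $P$ be a finitely generated free group, $W$ a finitely presented $kP$-module, and $V\subset W$ a finite-dimensional subspace. For a positive integer $d$, let $\Sigma(P,W,V)$ be the variety of pairs $(\sigma,\phi)$, where $\sigma:P\to\GL(d,\bar k)$ is a representation and $\phi:W\otimes\bar k\to\bar k^d$ is an equivariant linear map that is injective on $V\otimes\bar k$.

Fix a basis of $P$ and generators of $W$. By a {\em ball} we mean the span of the translates of the generators by all words of length at most $R$, where $R$ exceeds the lengths of the words in a presentation of $W$. If $V$ is a ball, then a point of $\Sigma(P,W,V)$ is the same thing as an injective map $\phi$ on $V\otimes\bar k$, together with invertible matrices $\sigma(x)$ for the basis elements $x$, such that
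\begin{equation}\label{e:partial}
\sigma(x)\phi(v)=\phi(xv)\quad\text{for all }v\in V\cap x^{-1}V.
\end{equation}
For each $\phi$, the possible $\sigma(x)$ form a coset of the pointwise stabiliser of a subspace, which is a connected group. It follows that $\Sigma(P,W,V)$ is non-empty and irreducible whenever $V$ contains a ball and $d$ is sufficiently large.

\begin{proof}[Proof of Proposition \ref{p:free}]
The cochain complex of the HNN presentation gives a presentation of $S$ with finitely many generators $u_i$, whose relations are $kF$-linear relations among the $u_i$ and $tu_i$. Use Lemma \ref{l:module} to choose a finitely presented $kA$-submodule $U$, with free complement, that contains the $u_i$. Then choose a finitely presented $kF$-submodule $W$ containing $U$ and $tU$. Choose balls $V_0\subset U$ containing the $u_i$, and $V_1\subset W$ containing $V_0+tV_0$. For large $d$, define
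$$\alpha,\beta:\Sigma(F,W,V_1)\to\Sigma(A,U,V_0).$$
Here $\alpha$ is restriction, and $\beta(\sigma,\phi)$ is the pair of maps $a\mapsto\sigma(tat^{-1})$ and $u\mapsto\phi(tu)$.

We claim that $\alpha$ is dominant. Extend a basis of $A$ to a basis of $F$, and let $V\supset V_1$ be a ball in $W$ for this basis. Then $V$ lies in a $kA$-submodule $U^+=U\oplus(kA)^b$ of $S$. For large $d$, the variety $\Sigma(A,U^+,V)$ is a non-empty open subset of $\Sigma(A,U,V_0)\times\bar k^{db}$, so its projection to $\Sigma(A,U,V_0)$ is dense. Given a point of $\Sigma(A,U^+,V)$, we can choose matrices satisfying (\ref{e:partial}) for the remaining basis elements of $F$. This produces a point of $\Sigma(F,W,V_1)$ with the same restriction to $(A,U)$, and proves the claim. The same argument, applied to the free factor $A'$ and the module $tU$, shows that $\beta$ is dominant.

Let $z=(\sigma,\phi)$ be given by Theorem \ref{t:frob}. It is defined over a finite field $k'$. Let $F$ act on the finite $k$-vector space $M=(k')^d$ by $\sigma$, and let $t$ act coordinatewise by ${\rm Fr}$. The equation $\beta(z)={\rm Fr}(\alpha(z))$ says that this defines an action of $H$, and that $\phi(tu)=t\phi(u)$ for $u\in U$. So the vectors $\phi(u_i)$ satisfy the defining relations of $S$. They are not all zero, as $\phi$ is injective on $V_0$. Thus $S$ has a non-zero finite quotient, which is the desired contradiction.
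\end{proof}

\section{Some questions}

We used the ring $\Z$ in an essential way in Section \ref{s:limit}, where solvable subgroups had to be finitely generated.

\begin{question}
Does every finitely generated linear group embed in a profinitely rigid group? Does $\SL(n,\Z[1/p])$, for $n\geq 3$?
\end{question}

The doubles in Theorem \ref{t:double} contain infinite Kazhdan groups, but our proof of their rigidity depends on their actions on trees.

\begin{question}
Is there an infinite profinitely rigid group with property (T)? In particular, is $\SL(3,\Z)$ profinitely rigid?
\end{question}

\end{document}
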